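\documentclass[envcountsame]{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\lgb}{\mathop{\overline{\log}}\nolimits}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}
\pagestyle{plain}
\title{On the Complexity of Deterministic Sorting on the SIMD Hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We determine the number of communication steps needed for deterministic
comparison sorting on the SIMD hypercube, where in each step all processors
use the same dimension. The fastest known algorithm for $N$ keys on $N$
processors, the non-uniform version of Sharesort, takes
$O(\log N\log\log N)$ steps. Earlier superlogarithmic lower bounds do not
apply to algorithms that, like Sharesort, make copies of keys.

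We prove that $\Omega(\log N\log\log N)$ steps are necessary. The algorithm
may be adaptive, copy keys, use the dimensions in any order, and send
unlimited control information. The bound also improves the
$\Omega(\log N\log\log N/\log\log\log N)$ bound of Plaxton and Suel for
shuffle-unshuffle sorting networks. More generally, we give matching upper
and lower bounds for every number $P\ge N$ of processors with memory for
$M\ge3$ keys each. In particular, $O(\log N)$ steps suffice if and only if
$PM\ge N^{1+\Omega(1)}$.
\end{abstract}

\section{Introduction}
\label{secIntro}

Sorting is the standard tool for moving data deterministically in a parallel
machine. Packet routing, load balancing and the simulation of shared memory
can all be built on it. Its complexity has therefore been studied on many
interconnection networks, and above all on the hypercube and its
relatives~\cite{LeightonBook}.

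In the \emph{SIMD hypercube}, every step selects one dimension, and all
processors communicate with their neighbors across that dimension. An
algorithm is \emph{normal} if, in addition, consecutive steps use consecutive
dimensions. Most classical hypercube algorithms are normal, and normal
algorithms run with constant slowdown on the shuffle-exchange network and the
cube-connected cycles~\cite{LeightonBook}.

On a network designed for the purpose, $N$ processors can sort $N$ keys in
$O(\log N)$ steps~\cite{AKS,Leighton85}. On hypercubic machines this bound
can be reached with randomization~\cite{ReifValiant,LeightonPlaxton}, or with
$N^{1+\varepsilon}$ processors~\cite{NassimiSahni}. For deterministic
algorithms on $N$ processors, Batcher's bound of $O(\log^2N)$~\cite{Batcher}
stood for two decades, until Cypher and Plaxton found
Sharesort~\cite{CypherPlaxton}. It takes $O(\log N(\log\log N)^2)$ steps, and
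a non-uniform version with precomputed tables takes $O(\log N\log\log N)$
steps (see also~\cite[Section~3.5]{LeightonBook}).

It has been open whether a deterministic normal algorithm can sort in
$O(\log N)$ steps. The closest result is due to Plaxton and
Suel~\cite{PS00}. Extending their work on the perfect shuffle~\cite{PS94},
they show that shuffle-unshuffle sorting \emph{networks} need depth
$\Omega(\log N\log\log N/\log\log\log N)$. Their proof also covers restricted
classes of adaptive algorithms, but it requires that keys are not copied.
This excludes sampling, broadcasting of splitters and enumeration sort, and
hence Sharesort. For algorithms that copy keys, we know of no earlier bound
beyond the trivial $\Omega(\log N)$.

Jacob, Lieber and Sitchinava~\cite{JLS} prove a lower bound in the presence of
copying in another setting. They show that their guided interval fusion
problem needs $\Omega(\log^2N)$ I/Os in the parallel external memory model.
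They divide the computation into stages, and equip each stage with a random
matching that is still hidden when the stage begins. Progress requires
matched atoms to come together. The key quantity is the \emph{multiplicity},
the number of matched pairs shared by two locations. Since the matching is
hidden, the multiplicity starts small, however the atoms were arranged. Since
an I/O merges only few locations, it stays small for a while. Thus the work of
a stage cannot be done in advance.

The difficulty in using this idea for sorting is that nothing is hidden by
the rules of the problem. The pairs that must come together are keys of nearly
equal value, and every comparison reveals something about them. Moreover, a
key with copies in two parts of the machine gives both parts a common point
of reference before they have communicated.

\subsection{Our Contributions}

In Section~\ref{secModel} we define the \emph{atomic SIMD hypercube}, with
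$P\ge N$ processors that store $M$ keys each. It restricts the handling of
keys but leaves computation and control information free. Write
$\lgb x=\max\{1,\log x\}$, with logarithms to base~$2$. We show that for
$M\ge3$ deterministic sorting in this model takes
\[
  \Theta\left(\log N\cdot\lgb\frac{\log N}{\lgb(PM/N)}\right)
\]
steps. For $P=N$ and constant $M$ this is $\Theta(\log N\log\log N)$. So the
question above has a negative answer for comparison-based algorithms, and
non-uniform Sharesort is optimal among them.

In Section~\ref{secOffsets} we construct the counterpart of the hidden
matching of~\cite{JLS}. It is a Gaussian vector of offsets that is added to
the keys. We prove that parts of the machine that have not communicated
cannot achieve high multiplicity, even if they share keys in an arbitrary
pattern. This is the main new tool.

In Section~\ref{secLower} we prove the lower bound (Theorem~\ref{thmLower}).
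The division into stages, each with its own hidden randomness and its own
multiplicity bound, follows~\cite{JLS}. From Plaxton and
Suel~\cite{PS94,PS00} we take three ideas: maintaining many classes of
uncompared keys, shifting the classes of one subnetwork against those of
another, and looking for a scale at which past and future dimensions have
small overlap. A sharper argument for finding this scale removes the factor
$\log\log\log N$. Hence our bound is new even for sorting networks.

In Section~\ref{secUpper} we adapt the recursion of Sharesort to match the
lower bound over the whole parameter range (Theorem~\ref{thmUpper}).

\section{Modeling}
\label{secModel}

Let $2\le N\le P$ be powers of two, and put $n=\log N$ and $\sigma=PM/N$. The
processors are addressed by the vectors of $\F_2^{\log P}$. There are $N$ keys
with distinct names, and an \emph{input} is a total order on them. Initially
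the $i$-th processor stores the key with name $i$, for $i\le N$. As
in~\cite{JLS}, a stored copy of a key is an indivisible \emph{atom}.

The \emph{state} of a processor consists of at most $M$ atoms and a control
string of any length, which includes its address and the time. The
\emph{configuration} is the list of all states. Each step has a \emph{mask}
$v\in\F_2^{\log P}$. Every processor $p$ receives the entire state of $p+v$
and learns the relative order of the at most $2M$ keys in the two states. We
say that these keys \emph{meet}. As an arbitrary function of the two states
and this order, $p$ then computes a new control string and keeps at most $M$
of the atoms. Both partners may keep the same key, which creates a copy.

The mask may depend on the input. We only require that each processor
determines it from its own state, and that all processors agree. On the
hypercube the masks are unit vectors. Our upper bound uses only those, while
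our lower bound allows all masks.

An algorithm \emph{sorts} in $T$ steps if, on every input and for every $i$,
the processor assigned to rank $i$ designates at time $T$ one of its atoms,
and this atom is the key of rank $i$. The assignment of ranks to processors
is arbitrary but fixed. An algorithm that has finished is continued with idle
steps.

\begin{lemma}\label{lemLocal}
Consider the runs of an algorithm on two inputs.
\begin{enumerate}
\item[(a)] If every pair of keys that meets up to time $t$ in the first run
is ordered alike in both inputs, then the runs coincide up to time $t$.
\item[(b)] Suppose that the configurations at time $t$ are equal. Let $A$ be
the span of the masks of steps $t+1,\dots,t'$ of the first run, and let
$\beta$ be a coset of $A$. If the keys stored in $\beta$ at time $t$ are
ordered alike in both inputs, then both runs use the same masks in these
steps, and have the same states in $\beta$ at time $t'$.
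\end{enumerate}
\end{lemma}
\begin{proof}
Both parts follow by induction on the steps. In (b), the state of a processor
in $\beta$ determines the next mask, and its partner also lies in $\beta$.
\qed
\end{proof}

The adversary records its commitments in a variant of the input patterns
of~\cite{PS94}.

\begin{definition}
A \emph{pattern} is an ordered partition of the keys into \emph{classes}. Some
singleton classes are marked \emph{dead}. All other classes, and their keys,
are \emph{live}. The \emph{width} is the number of live classes. Two distinct
keys of one class are \emph{classmates}.

An input is \emph{consistent} with the pattern if it respects the order of
the classes. The pattern is \emph{valid at time $t$} if, on every consistent
input, no classmates meet in the first $t$ steps.
\end{definition}

By Lemma~\ref{lemLocal}(a), all inputs consistent with a pattern that is valid
at time $t$ lead to the same configuration at time $t$. If the pattern has
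more live keys than live classes, there are several such inputs, so the
algorithm does not sort in $t$ steps.

To \emph{kill} a key, we remove it from its class and insert it as a dead
singleton directly before that class. This preserves validity and does not
increase the width.

\section{Multiplicity Bounds for Hidden Offsets}
\label{secOffsets}

Think of the machine as divided into blocks that have not yet communicated.
Each block selects a few of its keys and hopes that other blocks select keys
of nearly the same values. In this section we construct random values that
prevent this.

\subsection{Offsets for Blocks that Share Keys}

Let $Y$ be a finite set, let $L\ge1$ be an integer, and let
$(B_\beta)_{\beta\in\cB}$ be a finite family of subsets of $Y$ such that each
$y\in Y$ lies in $B_\beta$ for at most $L$ indices $\beta$.

For disjoint sets it is enough to add one random offset to all keys of
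$B_\beta$, since the block cannot notice it. For overlapping sets this fails.
A block can read the offsets of the other blocks from the keys it shares with
them, and all blocks can then use the sum of the offsets as a common origin.
We therefore give an offset to every intersection.

\begin{definition}\label{defOffsets}
For $S\subseteq\cB$ let $B_S=\bigcap_{\beta\in S}B_\beta$, with
$B_\emptyset=Y$. Let $\theta=(\theta_S)_{|S|\le L}$ be independent standard
Gaussian variables. The \emph{offset vector} of the family is
\[
  Z=Z(\theta)=\sum_{|S|\le L}L^{-|S|/2}\,\theta_S\,\one_{B_S}\in\R^Y .
\]
\end{definition}

The offsets are small. Each $Z_y$ has mean zero, and
\begin{equation}\label{eqVar}
  \operatorname{Var}Z_y\le(1+1/L)^L<3 .
\end{equation}
Nevertheless they keep the blocks from agreeing on an origin.

\begin{lemma}\label{lemFourier}
Let $\cM\subseteq\cB$ have size $m\ge1$, and let $a$ be a real number with
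$|a|\ge6L^2m$. For $\beta\in\cM$ let $f_\beta:\R^Y\to\mathbb{C}$ be a bounded
measurable function that depends only on the coordinates in $B_\beta$ and
satisfies $f_\beta(\xi+t\one_Y)=e^{\im at}f_\beta(\xi)$ for all $\xi$ and $t$.
Then
\[
  \E\Bigl|\sum_{\beta\in\cM}f_\beta(Z)\Bigr|^2
  \le(L+1)^2\sum_{\beta\in\cM}\E|f_\beta(Z)|^2 .
\]
\end{lemma}

The statement resembles the inequalities for read-$L$ families of
functions~\cite{Finner,GLSS}. Those require independent coordinates, whereas
the coordinates of $Z$ are strongly correlated. The proof is in
Appendix~\ref{appFourier}. It shows that, after weighting with the square
root of the Gaussian density, the Fourier transforms of the functions are
concentrated on sets of which no $L^2+1$ have a common point.

\subsection{The Multiplicity of a Selection}

Fix $w\in\R^Y$ and give each key $y$ the value $x_y=w_y+Z_y$.

\begin{definition}
A \emph{$(W,\delta)$-selection} of $\beta$ is a set $C_\beta\subseteq B_\beta$
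of at most $W$ keys, any two of which differ in value by more than $\delta$.
It must be a measurable function of the differences $x_y-x_z$ with
$y,z\in B_\beta$. Given selections for all $\beta\in\cM$, the
\emph{multiplicity} $\mu(Q)$ of an interval $Q$ is the number of pairs
$(\beta,y)$ with $y\in C_\beta$ and $x_y\in Q$.
\end{definition}

A \emph{grid interval} of length $\lambda$ is an interval
$[i\lambda,(i+1)\lambda)$ with $i\in\mathbb{Z}$. The next lemma plays the role
of the initial multiplicity bound in~\cite{JLS}. The important point is that
the factor $10L^2$ does not depend on the number $m$ of blocks.

\begin{lemma}\label{lemMult}
Let $|\cM|=m$ and $0<\delta\le1/(6L^2m^2W)$. For any $(W,\delta)$-selections
$(C_\beta)_{\beta\in\cM}$,
\[
  \E\sum_Q\mu(Q)^2\le10L^2\;\E\sum_{\beta\in\cM}|C_\beta| ,
\]
where $Q$ ranges over the grid intervals of length $\delta/2$.
\end{lemma}
\begin{proof}
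We use the Fej\'er kernel
$\omega(a)=\frac{1-\cos a\delta}{\pi\delta a^2}$. It satisfies
$0\le\omega\le\frac{\delta}{2\pi}$ and
\[
  \int_{\R}\omega(a)e^{\im au}\,da=\max\{0,\,1-|u|/\delta\}.
\]
Put $f_{\beta,a}=\sum_{y\in C_\beta}e^{\im ax_y}$ and
$c=\sum_\beta|C_\beta|\le mW$. Expanding the squares gives
\[
  \int\omega(a)|f_{\beta,a}|^2\,da=|C_\beta|
  \qquad\text{and}\qquad
  \int\omega(a)\Bigl|\sum_\beta f_{\beta,a}\Bigr|^2da\ge\frac12\sum_Q\mu(Q)^2 .
\]
The range $|a|<6L^2m$ contributes at most
$12L^2m\cdot\frac{\delta}{2\pi}\cdot c^2\le c$ to the second integral. For all
other $a$, Lemma~\ref{lemFourier} applies to the $f_{\beta,a}$ as functions of
$Z$. By the first identity, these $a$ contribute at most $(L+1)^2\,\E c$ in
expectation. Finally, $2(1+(L+1)^2)\le10L^2$.
\qed
\end{proof}

\section{The Lower Bound for Sorting}
\label{secLower}

Fix a deterministic algorithm, assume $n\ge5$, and put
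\[
  \kappa=\lceil\log(\sigma n^3)\rceil,\qquad L=2^\kappa .
\]
Then $M\le L$, $22n\le L$ and $PM/L\le N/n^3$. Call a key \emph{heavy} if more
than $L$ processors store it. At any time at most $N/n^3$ keys are heavy.

We divide time into \emph{epochs}, epochs into \emph{phases}, and phases into
\emph{stages}. For each phase the adversary refines its pattern, killing few
keys and increasing the width moderately.

\subsection{Phases of Small Overlap}

\begin{definition}
The \emph{overlap} of a sequence of masks $v_1,\dots,v_\ell$ is
\[
  \max_{0\le t\le\ell}\;
  \dim\bigl(\langle v_1,\dots,v_t\rangle\cap
            \langle v_{t+1},\dots,v_\ell\rangle\bigr).
\]
\end{definition}

For unit masks, this is the largest number of dimensions that are used both
before and after some point in time. In that case all cosets below are
subcubes.

Let $\Pi$ be a pattern that is valid at time $t_0$ and has no live key that is
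heavy at that time. Suppose that the next $\ell\le n$ steps have the same
masks on all consistent inputs, and that these masks have overlap at most
$r$, for an integer $r\ge\kappa$. Split these steps into
$J=\lceil\ell/r\rceil$ stages of at most $r$ steps, and let stage $j$ end at
time $t_j$.

Let $D_j$ be the span of the masks of stage $j$. For $0\le j\le J$ put
\[
  A_j=D_1+\dots+D_j,\qquad R_j=D_{j+1}+\dots+D_J,\qquad O_j=A_j\cap R_j .
\]
A \emph{$j$-block} is a coset of $A_j$, and a \emph{$j$-column} is a coset of
$O_j$. For $j<J$, a \emph{$j$-cell} is a coset of $O_j+D_{j+1}$. Different
$j$-blocks do not communicate between the times $t_0$ and $t_j$. Furthermore:
\begin{enumerate}
\item[(G1)] No atom enters or leaves a $j$-cell during stage $j+1$.
\item[(G2)] A $j$-cell consists of at most $2^r$ $j$-columns. They lie in
different $j$-blocks, and each has at most $2^r$ processors.
\item[(G3)] Every $(j+1)$-column lies in a $j$-cell.
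\end{enumerate}
Property (G1) is immediate. For (G2), note that $D_{j+1}$ and $O_j$ have
dimension at most $r$, and that $O_j+D_{j+1}\subseteq R_j$ implies
$(O_j+D_{j+1})\cap A_j=O_j$. For (G3), the inclusion $D_{j+1}\subseteq R_j$
gives $O_{j+1}\subseteq(A_j+D_{j+1})\cap R_j=O_j+D_{j+1}$.

We now draw a random consistent input. Take a live class $Y$ and an index
$0\le j<J$. For each $j$-block $\beta$, let $B_\beta$ be the set of keys of $Y$
stored in $\beta$ at time $t_0$. These sets are the same for all consistent
inputs, and every key lies in at most $L$ of them. Let $Z^{Y,j}$ be the offset
vector of this family. For $y\in Y$ put
\[
  x_y=U_y+\sum_{j=0}^{J-1}Z^{Y,j}_y ,
\]
where $U_y$ is uniform in $[0,1)$, and all $U_y$ and $Z^{Y,j}$ are
independent. The input $x$ orders each live class by these values, with ties
broken by name. Set
\[
  \delta_j=2^{-3r}L^{-4-6j}.
\]

\begin{definition}
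A key $y$ is \emph{hit} in stage $j+1$ if, at time $t_j$, some $j$-cell stores
both $y$ and a classmate $z$ with $|x_y-x_z|\le\delta_{j+1}$.
\end{definition}

The keys that have not been hit are well separated within their columns. The
columns of a cell were filled by different blocks, so Lemma~\ref{lemMult}
bounds the multiplicity of these keys in the cell. The terms $U_y$ then
separate almost all of them at the slightly finer scale $\delta_{j+1}$. This
argument is carried out in Appendix~\ref{appStage} and gives the following.

\begin{lemma}\label{lemStage}
For $0\le j<J$, the expected number of keys that are hit in stage $j+1$ and in
no earlier stage is at most $19PM/L^2$.
\end{lemma}

\begin{lemma}\label{lemPhase}
Let a pattern be valid at time $t_0$. Suppose that the next $\ell\le n$ masks
are the same on all consistent inputs and have overlap at most $r$, for an
integer $r\ge\kappa$. Then the pattern has a refinement that is valid at time
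$t_0+\ell$, has at most $2N/n^3$ more dead keys, and whose width is larger by
a factor of at most $2^{15r+6\kappa\ell/r}$.
\end{lemma}
\begin{proof}
Kill the heavy live keys, call the resulting pattern $\Pi$, and draw $x$ as
above. Call a live key $y$ \emph{bad} if it is hit in some stage or if
$|x_y-U_y|\ge L$. By~\eqref{eqVar} and Chebyshev's inequality, the latter has
probability at most $3J/L^2$. With Lemma~\ref{lemStage}, the expected number
of bad keys is at most $22nPM/L^2\le N/n^3$. Fix an outcome $x$ with at most
this many bad keys.

Split every live class according to the grid intervals of length $\delta_J$
that contain the values $x_y$, and order the parts increasingly. In each
part, the bad keys become dead singletons and are placed first, in the order
of the input $x$. The remaining keys of the part, if any, form one live class.
Call the result $\Pi'$. All its live keys have values in $(-L,L+1)$, so the
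width grows by a factor of at most
\[
  (2L+1)/\delta_J\le2^{3r}L^{6(J+1)}\le2^{3r+12\kappa+6\kappa\ell/r}
  \le2^{15r+6\kappa\ell/r}.
\]

It remains to check validity. Let $y$ and $z$ meet up to time $t_J$ in the run
on $x$. If they lie in different classes of $\Pi$ or in different grid
intervals, then $\Pi'$ separates them and orders them as $x$ does. Otherwise
they meet in some stage $j+1$, since $\Pi$ is valid at time $t_0$. By (G1) they
share a $j$-cell at time $t_j$, and $|x_y-x_z|<\delta_J\le\delta_{j+1}$. So both
are hit, and again $\Pi'$ separates them and orders them as $x$ does. By
Lemma~\ref{lemLocal}(a), every input consistent with $\Pi'$ has the same run
as $x$ up to time $t_J$. In this run no classmates of $\Pi'$ meet.
\qed
\end{proof}

\subsection{Dividing an Epoch into Phases}

The main cost of a phase is its overlap. We therefore look for a value of $r$
such that far fewer than $\ell/r$ phases of overlap $r$ cover $\ell$ steps.
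Each phase that has to be ended accounts for $r$ linear dependencies among
the masks, and only a third of them can come from smaller scales. This yields
the next lemma, which is proved in Appendix~\ref{appScale}.

\begin{lemma}\label{lemScale}
Let $r_0,h\ge1$ be integers. For every sequence of $\ell$ masks there is an
$r\in\{r_0,4r_0,\dots,4^{h-1}r_0\}$ such that the sequence can be cut into at
most $1+\frac{3\ell}{2hr}$ consecutive segments of overlap at most $r$.
\end{lemma}

An epoch consists of $\ell=\lfloor n/2\rfloor$ steps. From now on let
$h=\lfloor\frac16\log(n/\kappa)\rfloor$.

\begin{lemma}\label{lemEpoch}
Let $h\ge1$. Every pattern that is valid at time $t$ has a refinement that is
valid at time $t+\ell$, has at most $2N/n^2$ more dead keys, and whose width
is larger by a factor of at most $2^{30n/h}$.
\end{lemma}
\begin{proof}
Kill the heavy live keys. We claim that the masks of the epoch are now the
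same on all consistent inputs. It is enough to consider two inputs that
differ by exchanging classmates $y,z$ of consecutive ranks. The span of the
$\ell$ masks used on the first input has at least $\sqrt N$ cosets. Since
$h\ge1$, we have $\sqrt N>L$, so some coset does not store $y$ at time $t$. The
claim follows from Lemma~\ref{lemLocal}(b).

Apply Lemma~\ref{lemScale} to these masks with $r_0=4^h\kappa$. Since
$4^{3h}\kappa\le n$, the resulting $r$ satisfies $h\kappa\le r\le n/h$. Apply
Lemma~\ref{lemPhase} to the segments in turn. In total, at most
$(2\ell+1)N/n^3\le2N/n^2$ keys die. The width grows by a factor whose
logarithm is at most
\[
  \Bigl(1+\frac{3\ell}{2hr}\Bigr)15r+\frac{6\kappa\ell}{r}
  \le\frac{15n}{h}+\frac{12n}{h}+\frac{3n}{h}=\frac{30n}{h}.
\]
\qed
\end{proof}

\begin{theorem}\label{thmLower}
Every deterministic algorithm that sorts $N$ keys on the atomic SIMD hypercube
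with $P\ge N$ processors and memory $M$, even with arbitrary masks, takes
\[
  \Omega\left(\log N\cdot\lgb\frac{\log N}{\lgb(PM/N)}\right)
\]
steps.
\end{theorem}
\begin{proof}
Let the algorithm take $T$ steps. We first show $T\ge n$. Otherwise take any
run, and consider the coset of the span of its masks that contains the
processor assigned to rank $1$. This coset misses some key at time $0$. By
Lemma~\ref{lemLocal}(b), making this key the minimum does not change the
output of that processor, a contradiction.

Now let $h\ge60$. Start at time $0$ with a single live class and apply
Lemma~\ref{lemEpoch} for $\lfloor h/60\rfloor\le n$ epochs. The final pattern
has width at most $\sqrt N$ and at least $N-2N/n>\sqrt N$ live keys. Hence
$T>\lfloor h/60\rfloor\lfloor n/2\rfloor$.

Together these bounds give $T=\Omega(n\lgb(n/\kappa))$. Since
$\kappa=O(\max\{\lgb\sigma,\log n\})$, we have
$\lgb(n/\kappa)=\Omega(\lgb(n/\lgb\sigma))$.
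\qed
\end{proof}

\subsection{Consequences and the Role of Randomization}

\begin{corollary}\label{corMain}
The following need $\Omega(\log N\log\log N)$ steps or levels to sort $N$ keys:
\begin{enumerate}
\item[(a)] deterministic comparison-based algorithms on the SIMD hypercube,
and in particular normal ones, with $P\ge N$ and
$PM\le N\cdot2^{(\log N)^{1-\varepsilon}}$ for a constant $\varepsilon>0$;
\item[(b)] such algorithms on $N$ processors with unlimited memory, if a
message carries at most $(\log N)^{O(1)}$ keys;
\item[(c)] shuffle-unshuffle sorting networks.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (a) is a special case of Theorem~\ref{thmLower}. In (b), a processor
collects only $(\log N)^{O(1)}$ keys within $\log^2N$ steps, so (a) applies.
In (c), a shuffle or unshuffle only rotates the address bits. After renaming
the wires, every level is a step with a unit mask and $M=1$.
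\qed
\end{proof}

Unlike the bound in~\cite{JLS}, ours cannot be extended to randomized
algorithms. Leighton and Plaxton~\cite{LeightonPlaxton} construct a hypercubic
comparator network of depth $O(\log N)$ that sorts almost all inputs, and a
random permutation can be applied in $O(\log N)$ steps in our model. So for
$P=N$ and constant $M$, randomization saves a factor of $\Theta(\log\log N)$.
This is also the reason why the adversary draws new offsets for each phase,
depending on the current placement of the copies.

Two assumptions are essential to the proof. Keys are accessed only by
comparisons, and all processors use the same mask in a step. We make no claim
about algorithms that inspect the bits of the keys, or that use different
dimensions at different processors at the same time.

\section{Upper Bounds}
\label{secUpper}

For $P=N$ and constant memory, Theorem~\ref{thmLower} is matched by
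non-uniform Sharesort~\cite{CypherPlaxton,LeightonBook}, which does not need
long control messages. In our model the bound is tight for all parameters.

\begin{theorem}\label{thmUpper}
For $P\ge N$ and $M\ge3$, the atomic SIMD hypercube can sort $N$ keys
deterministically, with a fixed sequence of unit masks, in
\[
  O\left(\log N\cdot\lgb\frac{\log N}{\lgb(PM/N)}\right)
\]
steps.
\end{theorem}

The algorithm uses the recursion of Sharesort, which replaces a $2^k$-way
merge by two rounds of $2^{k/2}$-way merges in smaller subcubes. Free control
information makes the routing between the rounds simple. The recursion stops
when the spare memory or the spare processors suffice to compare all pairs of
a subproblem. The details are in Appendix~\ref{appUpper}.

By Theorems~\ref{thmLower} and~\ref{thmUpper}, $O(\log N)$ steps suffice
exactly when $PM\ge N^{1+\Omega(1)}$. In particular, with constant memory, the
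polynomial surplus of processors used by Nassimi and
Sahni~\cite{NassimiSahni} is necessary.

\newpage
\appendix
\section{Appendix}

\subsection{Proof of Lemma~\ref{lemFourier}}
\label{appFourier}

We work in the Euclidean space of the vectors $\theta$, with standard basis
$(e_S)_{|S|\le L}$. Put $u_S=L^{|S|/2}e_S$ for $|S|\le L$, and $u_S=0$ for
$|S|=L+1$. The linear map $Z$ satisfies $Z(u_S)=\one_{B_S}$ in both cases,
because any $L+1$ of the sets have an empty intersection. In particular,
$u_\emptyset$ is a unit vector with $Z(u_\emptyset)=\one_Y$.

\subsubsection{Splitting the Common Shift.}
Let $k=L^2+1$. For a $k$-element set $I\subseteq\cM$ and $\beta\in I$, define
\[
  g_{I,\beta}=\sum_{s=0}^{L}\frac{1}{k\binom{k-1}{s}}
  \sum_{\substack{S\subseteq I\setminus\{\beta\}\\|S|=s}}
  \bigl(u_S-u_{S\cup\{\beta\}}\bigr).
\]
These vectors have three properties:
\begin{equation}\label{eqSplit}
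  Z(g_{I,\beta})\text{ vanishes on }B_\beta,\qquad
  \sum_{\beta\in I}g_{I,\beta}=u_\emptyset,\qquad
  0<\|g_{I,\beta}\|\le\frac{L+1}{k}.
\end{equation}
The first holds since $Z(u_S-u_{S\cup\{\beta\}})=\one_{B_S\setminus B_\beta}$.

For the second, let $\bar u_s$ be the average of $u_S$ over the $s$-element
subsets of $I$. There are $k\binom{k-1}{s}$ pairs $(\beta,S)$ with $\beta\in I$,
$S\subseteq I\setminus\{\beta\}$ and $|S|=s$. For a uniformly chosen pair, both
$S$ and $S\cup\{\beta\}$ are uniform among the subsets of their size. So the
sum equals $\sum_{s=0}^L(\bar u_s-\bar u_{s+1})=u_\emptyset$.

For the third, the coefficient of $e_\emptyset$ is $1/k$, so the vector is
nonzero. The vectors $u_S$ and $u_{S\cup\{\beta\}}$ in its definition are
pairwise orthogonal. Since $\binom{L^2}{s}\ge L^s$ for $0\le s\le L$,
\[
  \|g_{I,\beta}\|^2\le\sum_{s=0}^L\frac{L^s+L^{s+1}}{k^2\binom{k-1}{s}}
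  \le\frac{(L+1)^2}{k^2}.
\]

\subsubsection{Locating the Fourier Transforms.}
Let $\gamma$ be the density of $\theta$, and put
$\varphi_\beta(\theta)=f_\beta(Z(\theta))\sqrt{\gamma(\theta)}$. Let
$\hat\varphi_\beta(\alpha)$ be its unitary Fourier transform, with kernel
proportional to $e^{-\im\langle\alpha,\theta\rangle}$. By Plancherel's
theorem, the lemma is equivalent to
\begin{equation}\label{eqGoal}
  \Bigl\|\sum_\beta\hat\varphi_\beta\Bigr\|_2
  \le(L+1)\Bigl(\sum_\beta\|\hat\varphi_\beta\|_2^2\Bigr)^{1/2}.
\end{equation}

Suppose that a unit vector $u$ and a real number $b$ satisfy
$f_\beta(Z(\theta+tu))=e^{\im bt}f_\beta(Z(\theta))$ for all $\theta$ and $t$.
Write $\theta=tu+\theta'$ with $\theta'\perp u$. Then $\varphi_\beta$ is
$e^{\im bt-t^2/4}$ times a function of $\theta'$. Hence
$|\hat\varphi_\beta(\alpha)|^2$ is $e^{-2(\langle\alpha,u\rangle-b)^2}$ times a
function of the component of $\alpha$ orthogonal to $u$. The tail bound for a
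Gaussian of variance $1/4$ gives, for $\lambda\ge0$,
\begin{equation}\label{eqTail}
  \int_{|\langle\alpha,u\rangle-b|\ge\lambda}|\hat\varphi_\beta(\alpha)|^2\,d\alpha
  \le2e^{-2\lambda^2}\|\hat\varphi_\beta\|_2^2 .
\end{equation}
By the assumptions on $f_\beta$ and by~\eqref{eqSplit}, this applies to
$u=u_\emptyset$ with $b=a$, and to $u=g_{I,\beta}/\|g_{I,\beta}\|$ with $b=0$.

Let $\Gamma_\beta$ be the set of all $\alpha$ such that
\[
  |\langle\alpha,u_\emptyset\rangle-a|<\frac{|a|}{2}
  \qquad\text{and}\qquad
  |\langle\alpha,g_{I,\beta}\rangle|<\frac{|a|}{2k}
\]
for all $k$-element sets $I\subseteq\cM$ that contain $\beta$. These are at
most $2m^{k-1}$ conditions. Each fails on a set of the form
in~\eqref{eqTail}, with $\lambda\ge\frac{|a|}{2(L+1)}\ge\frac32Lm$. Hence the
integral of $|\hat\varphi_\beta|^2$ outside $\Gamma_\beta$ is at most
$\eta\|\hat\varphi_\beta\|_2^2$, where $\eta=4m^{k-1}e^{-9L^2m^2/2}$. Note that
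\[
  m\eta\le\bigl(4m^2e^{-9m^2/2}\bigr)^{L^2}\le1 .
\]

No point $\alpha$ lies in $k$ of the sets $\Gamma_\beta$. Indeed, if it lay in
$\Gamma_\beta$ for all $\beta\in I$, then~\eqref{eqSplit} would give
$|\langle\alpha,u_\emptyset\rangle|<|a|/2$, contradicting the first condition.
So the Cauchy--Schwarz inequality, applied pointwise, gives
\[
  \Bigl\|\sum_\beta\hat\varphi_\beta\one_{\Gamma_\beta}\Bigr\|_2^2
  \le L^2\sum_\beta\|\hat\varphi_\beta\|_2^2,
  \qquad
  \Bigl\|\sum_\beta\hat\varphi_\beta(1-\one_{\Gamma_\beta})\Bigr\|_2^2
  \le m\eta\sum_\beta\|\hat\varphi_\beta\|_2^2 .
\]
The triangle inequality now yields~\eqref{eqGoal}.
\qed

\subsection{Proof of Lemma~\ref{lemStage}}
\label{appStage}

Fix a live class $Y$ and a $j$-cell $X$. Let $c$ be the number of atoms of
keys of $Y$ stored in $X$ at time $t_j$. For $y\in Y$, let $H_y$ be the event
that $y$ is not hit in stages $1,\dots,j$ and that, at time $t_j$, the cell $X$
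stores $y$ and a classmate $z$ with $|x_y-x_z|\le\delta_{j+1}$. We prove
\begin{equation}\label{eqCell}
  \sum_{y\in Y}\Pr[H_y]\le19L^{-2}\,\E c .
\end{equation}
The lemma follows by summing over all $Y$ and $X$, since the machine stores at
most $PM$ atoms.

\subsubsection{Multiplicity in the Cell.}
Let $\cM$ be the set of $j$-blocks that intersect $X$. By (G2) we have
$m=|\cM|\le2^r$, and $X\cap\beta$ is a single $j$-column for each
$\beta\in\cM$. Consider the keys of $Y$ stored in this column at time $t_j$. Let
$C_\beta$ consist of those whose value differs by more than $\delta_j/2$ from
the values of all the others. Then $C_\beta\subseteq B_\beta$ and
$|C_\beta|\le W$, where $W=2^rL$.

Condition on all random variables except $Z^{Y,j}$. The order of the keys
stored in $\beta$ at time $t_0$ is then determined by the differences
$x_y-x_z$ with $y,z\in B_\beta$. By Lemma~\ref{lemLocal}(b), these differences
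also determine the contents of the column at time $t_j$, and hence $C_\beta$.
So $C_\beta$ is a $(W,\delta_j/2)$-selection. Moreover,
\[
  \delta_j/2\le\frac{1}{2L^4\,2^{3r}}\le\frac{1}{6L^2m^2W}.
\]
We apply Lemma~\ref{lemMult} and remove the conditioning. With $Q$ ranging
over the grid intervals of length $\delta_j/4$, we obtain
\begin{equation}\label{eqMu}
  \E\sum_Q\mu(Q)^2\le10L^2\,\E c .
\end{equation}

We must also account for the keys outside the selections. Let $\nu(Q)$ be the
number of keys of $Y$ stored in $X$ at time $t_j$ whose value lies in $Q$ or
in one of the four nearest grid intervals on either side. Then
\begin{equation}\label{eqNu}
  \sum_Q\nu(Q)\le9c .
\end{equation}

\subsubsection{Varying One Key.}
Fix $y\in Y$. Let $Q_y$ be the grid interval that contains $x_y$, and let
$\chi_y$ be the indicator of the event $y\in\bigcup_\beta C_\beta$. We claim
that
\begin{equation}\label{eqOne}
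  \Pr[H_y]\le2L^{-3}\,\E\Bigl[\chi_y\sqrt{\nu(Q_y)}\Bigr].
\end{equation}
The grid intervals of length $\delta_j/2$ partition $[0,1)$. Condition on all
random variables except $U_y$, and on the interval $\Delta$ of this partition
that contains $U_y$. It suffices to prove~\eqref{eqOne} under this
conditioning. We may assume that $H_y$ occurs for some value $u\in\Delta$ of
$U_y$, as otherwise the left side is zero.

For $U_y=u$, the key $y$ is not hit in stages $1,\dots,j$. By (G1), every
classmate that meets $y$ up to time $t_j$ is therefore at distance more than
$\delta_j$ from $y$. The same holds for every classmate that shares a
$j$-column with $y$ at time $t_j$. For $j\ge1$ this follows from (G3) and (G1),
because the two keys shared a $(j-1)$-cell at time $t_{j-1}$. For $j=0$ there is
no such classmate, because $0$-columns are single processors and $\Pi$ is
valid at time $t_0$.

Moving $U_y$ within $\Delta$ changes $x_y$ by less than $\delta_j/2$. By
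Lemma~\ref{lemLocal}(a), the run up to time $t_j$ is thus the same for all
$U_y\in\Delta$. In this run $X$ stores $y$ at time $t_j$, and $y$ remains at
distance more than $\delta_j/2$ from its classmates in the same column. So
$\chi_y=1$ for all $U_y\in\Delta$.

Let $\nu_0$ be the number of classmates stored in $X$ at time $t_j$ that are
within $\delta_{j+1}$ of $x_y$ for some $U_y\in\Delta$. The conditional
probability of $H_y$ is at most
\[
  \min\Bigl\{1,\;\nu_0\,\frac{2\delta_{j+1}}{\delta_j/2}\Bigr\}
  =\min\{1,4L^{-6}\nu_0\}\le2L^{-3}\sqrt{\nu_0}.
\]
For every $U_y\in\Delta$, these $\nu_0$ keys are at distance less than
$\delta_j$ from $x_y$. Hence $\nu_0\le\nu(Q_y)$, which proves~\eqref{eqOne}.

\subsubsection{Summing over the Keys.}
At most $\mu(Q)$ keys have $\chi_y=1$ and $Q_y=Q$. So
\eqref{eqMu}, \eqref{eqNu}, \eqref{eqOne} and the Cauchy--Schwarz inequality
give
\[
  \sum_{y\in Y}\Pr[H_y]
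  \le2L^{-3}\,\E\sum_Q\mu(Q)\sqrt{\nu(Q)}
  \le2L^{-3}\sqrt{10L^2\,\E c}\,\sqrt{9\,\E c}\,.
\]
Since $2\sqrt{90}<19$, this proves~\eqref{eqCell}.
\qed

\subsection{Proof of Lemma~\ref{lemScale}}
\label{appScale}

Let the masks be $v_1,\dots,v_\ell$. For each of the $h$ values of $r$, cut the
sequence greedily from the left, ending a segment as soon as its overlap
reaches $r$. Appending one mask increases the overlap by at most one. So we
obtain some number $c_r$ of \emph{full} segments of overlap exactly $r$, and at
most one further segment of smaller overlap. It suffices to show
\begin{equation}\label{eqPack}
  \sum_r\tfrac23\,r\,c_r\le\ell ,
\end{equation}
because then some $r$ has $c_r\le\frac{3\ell}{2hr}$.

In each full segment, choose a \emph{center} $t$ such that the span of its
masks up to position $t$ and the span of its masks after position $t$
intersect in dimension $r$. Choose a basis of this intersection. Every basis
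vector $w$ is a combination of the masks on either side of the center. This
gives a vector $\lambda\in\F_2^\ell$, supported in the segment, with
\[
  \sum_{i}\lambda_iv_i=0\qquad\text{and}\qquad\sum_{i\le t}\lambda_iv_i=w .
\]
Call the $rc_r$ vectors obtained in this way the \emph{witnesses} of scale $r$.
Let $V_r\subseteq\F_2^\ell$ be the span of all witnesses of scale at most $r$,
and put $V_{r_0/4}=\{0\}$.

Fix $r$. Consider the linear map
$\Phi(\lambda)=\bigl(\sum_{i\le t}\lambda_iv_i\bigr)_t$, where $t$ ranges over
the $c_r$ centers of scale $r$. For a witness of any scale, the component at $t$
is zero unless its segment contains both $t$ and $t+1$. This has two
consequences. First, the witnesses of scale $r$ have linearly independent
images, so $\dim\Phi(V_r)\ge rc_r$. Second, each smaller scale has at most one
segment containing both $t$ and $t+1$. So at most $r/4+r/16+\dots\le r/3$
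witnesses of smaller scale have a nonzero component at $t$, and
$\dim\Phi(V_{r/4})\le rc_r/3$. Therefore
\[
  \dim V_r-\dim V_{r/4}\ge\dim\Phi(V_r)-\dim\Phi(V_{r/4})\ge\tfrac23\,r\,c_r .
\]
Summing over $r$ gives~\eqref{eqPack}.
\qed

\subsection{Proof of Theorem~\ref{thmUpper}}
\label{appUpper}

\subsubsection{Basic Operations.}
A \emph{$d$-cube} is a subcube of the first $N$ processors that is spanned by
the lowest $d$ dimensions. Between operations, each of its processors holds
one key. All $d$-cubes can simultaneously perform each of the following in
$O(d)$ steps, with a fixed sequence of unit masks.
\begin{enumerate}
\item[(O1)] Share all control information, by one exchange in each dimension.
\item[(O2)] Route one atom per processor according to a permutation known to
the whole cube. This is done by simulating a Bene\v{s} network, which
realizes every permutation by exchanges along the dimensions
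$1,\dots,d,\dots,1$~\cite{Benes,LeightonBook}.
\item[(O3)] Learn the order of a known set of at most
$2^{\lfloor d/2\rfloor}$ keys, by enumeration as in~\cite{NassimiSahni}.
Copies of these keys are routed to the diagonal of a square array and
broadcast along its rows and columns. Then (O1) is applied. Three atoms per
processor suffice.
\end{enumerate}

In a \emph{$k$-instance}, the keys of a cube are partitioned into a sequence
of \emph{groups}, and each group into at most $2^k$ \emph{chains}. The whole
cube knows these partitions and the order within each chain. The task is to
arrange the keys by group, and by value within each group. Sorting is a
$k$-instance in the $n$-cube for any $k\ge n$. A final use of (O2) produces any
desired assignment of the ranks to the first $N$ processors.

\begin{lemma}\label{lemSplit}
Let $k\ge2$, $d\ge8k$ and $b=\lfloor d/8\rfloor$. In $O(d)$ steps, a
$k$-instance in a $d$-cube can be reduced to $k$-instances in its
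$(d-b)$-cubes.
\end{lemma}
\begin{proof}
For every multiple $\rho$ of $2^{d-b}$ with $0<\rho<2^d$, we find the set of the
first $\rho$ keys of the target arrangement. Then (O2) moves every key to the
correct subcube, which inherits the groups and chains.

For a given $\rho$, at most one group is in doubt. We maintain a set of
\emph{candidates}, initially this group, and a number $\rho'$ such that it
remains to find the $\rho'$ smallest candidates. Suppose that there are $c>0$
candidates, and let $u=\lceil c/2^{3b}\rceil$. Sample the $u$-th, $2u$-th,
\dots\ candidate of each chain. Over all $\rho$ there are at most
$2^{4b}\le2^{\lfloor d/2\rfloor}$ samples, so one use of (O3) orders them. If
$u=1$, this finishes the task for $\rho$.

Otherwise, the $i$-th smallest sample for $\rho$ has rank between $iu$ and
$(i+2^k)u$ among the candidates. If $(i+2^k)u\le\rho'$, then it and the
candidates before it in its chain are among the $\rho'$ smallest. If
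$iu>\rho'$, then it and the candidates after it in its chain are not. Remove
all candidates decided in this way, and update $\rho'$.

At most $2^k$ samples remain, and a chain with $s$ remaining samples has fewer
than $(s+1)u$ remaining candidates. As $b\ge k\ge2$, the number of candidates
drops to at most $2^{k+1}u\le2^{k+2}c/2^{3b}\le c/2^b$. Since $d\le12b$, a
constant number of rounds suffices.
\qed
\end{proof}

\subsubsection{The Recursion.}
For a power of two $k\ge2$, let $\tau(k)$ be the largest number of steps
needed for $k$-instances in $d$-cubes with $d<8k$. Each use of
Lemma~\ref{lemSplit} reduces the dimension by at least one twelfth. So for
every $d$, a $k$-instance in a $d$-cube takes at most $O(d)+\tau(k)$ steps.

Let $k\ge4$. Divide each group of a $k$-instance into at most $2^{k/2}$
subgroups of at most $2^{k/2}$ chains. Sorting the subgroups is a
$(k/2)$-instance. After (O1), the sorted subgroups are the chains of a second
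$(k/2)$-instance, whose solution solves the original one. Hence
\[
  \tau(k)\le2\tau(k/2)+O(k).
\]

We have $\tau(2)=O(1)$ by bitonic sort~\cite{Batcher}. If $16k\le\log\sigma$,
then every $d<8k$ satisfies $M\ge2^d$ or $P/N\ge2^d$. In the first case, every
processor collects all keys of its cube in $d$ steps. In the second case, $d$
unused dimensions extend each $d$-cube to a subcube of dimension $2d$, in which
(O3) orders all its keys, and (O2) then arranges them. Thus $\tau(k)=O(k)$
whenever $k\le\max\{2,\frac1{16}\log\sigma\}$.

The recurrence now gives $\tau(k)=O(k\lgb(k/\lgb\sigma))$. The sequence of
masks depends only on $N$, $P$ and $M$. Taking for $k$ the smallest power of two
that is at least $\max\{2,n\}$ proves the theorem.
\qed

\end{document}
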